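\documentclass[11pt,reqno,a4paper]{amsart}
\usepackage{amsmath,amssymb,enumerate}
\newcommand{\eps}{\varepsilon}
\newcommand{\N}{\mathbb{N}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Hy}{\mathbb{H}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Leb}{\mathrm{Leb}}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\title[The projection of the geodesic flow]{Dimension and recurrence rates for the projection of the geodesic flow on hyperbolic manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We compute the dimension of the projection on the manifold of every ergodic measure of the geodesic flow of a compact hyperbolic manifold. If the measure has entropy $h$, and $\kappa$ is the least dimension of a totally geodesic subspace that it charges, the projection is exact dimensional of dimension $\min\{1+2h,\kappa\}$. It is absolutely continuous with respect to $\kappa$-dimensional volume when $1+2h>\kappa$. In constant curvature, this extends to all dimensions the theorem of Ledrappier and Lindenstrauss for surfaces. We deduce that, for an equilibrium state on an $N$-manifold, the recurrence rate of the position is $\min\{2h,N-1\}$.
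\end{abstract}

\maketitle

\section{Introduction}
\subsection{Poincar\'e recurrence and projections}
The works of Boshernitzan \cite{Bos} and of Barreira and Saussol \cite{BS} relate return times to the dimension of the invariant measure. When only an observation of the system is available, the relevant dimension is that of the push-forward measure \cite{RS}. Rousseau \cite{Ro} developed this theory for flows. His main example is the geodesic flow of a compact negatively curved manifold $M$, observed through the canonical projection $\Pi:T^1M\to M$. For an equilibrium state $\nu$, he expressed the recurrence rates of the position in terms of the local dimensions of $\Pi_*\nu$. These dimensions remain to be computed, and he obtained explicit rates for the Liouville measure and on surfaces.

The case of surfaces rests on a theorem of Ledrappier and Lindenstrauss \cite{LL}: the projection of an invariant measure has the same dimension as the measure if this dimension is at most $2$, and is absolutely continuous otherwise. E.~J\"arvenp\"a\"a, M.~J\"arvenp\"a\"a and Leikas \cite{JJL} showed that preservation of dimension fails when $N=\dim M\geq3$, as does the transversality on which the proof is based.

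For $N\geq3$ the problem is of Kakeya type. By results of Zahl \cite{Za} for lines and of Li \cite{Li} for geodesics, an invariant set of dimension $2q-1+s$, where $1\le q\le N-1$ is an integer and $0\le s\le1$, projects onto a set of dimension at least $q+s$. This allows about half of the dimension to be lost. It guarantees a projection of full dimension only from dimension $2N-2$ on, whereas one would hope for $N$. The estimates of Wang and Zahl \cite{WZ} in $\R^3$ (see \cite{Ku} for recent announcements in higher dimensions) require non-concentration hypotheses on the lines, and they do not give absolute continuity.

We solve the problem for all ergodic measures on compact hyperbolic manifolds. Totally geodesic subspaces turn out to be the only obstruction.

\subsection{Statement of the principal results}
Let $M=\Gamma\backslash\Hy^N$ be a compact manifold of curvature $-1$, with $N\geq2$, and let $\Psi$ be its geodesic flow. Let $\nu$ be an ergodic invariant probability measure and $h$ its entropy. The dimension of $\nu$ is $1+2h$.

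\begin{definition}
We denote by $\kappa=\kappa(\nu)\in\{1,\dots,N\}$ the least dimension of a complete totally geodesic subspace of $\Hy^N$ whose unit tangent bundle has positive measure for the lift of $\nu$.
\end{definition}

\begin{theorem}\label{main}
For $\Pi_*\nu$-almost every $p\in M$,
\[\lim_{r\to0}\frac{\log\Pi_*\nu(B(p,r))}{\log r}=\min\{1+2h,\kappa\}.\]
If $1+2h>\kappa$, then $\Pi_*\nu$ is absolutely continuous with respect to the $\kappa$-dimensional Hausdorff measure.
\end{theorem}

No mixing, Gibbs property or product structure is assumed. Large entropy forces $\kappa=N$, which gives the following.

\begin{corollary}\label{large}
If $N\geq3$ and $h>N-2$, then $\Pi_*\nu$ is absolutely continuous with respect to the volume. In particular, on a compact hyperbolic $3$-manifold, every ergodic measure of dimension greater than $3$ has an absolutely continuous projection.
\end{corollary}

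As in \cite{Ro}, the return time of the position of $(p,v)\in T^1M$ is
\[\tau_r^{\Psi,\Pi}(p,v)=\inf\{t>r:\Pi(\Psi_t(p,v))\in B(p,r)\}.\]

\begin{theorem}\label{rec}
Let $\nu$ be the equilibrium state of a H\"older potential. Then $\kappa=N$, and for $\nu$-almost every $(p,v)$,
\[\lim_{r\to0}\frac{\log\tau_r^{\Psi,\Pi}(p,v)}{-\log r}=\min\{2h,N-1\}.\]
\end{theorem}

Since Theorem~\ref{main} covers all ergodic measures, it also applies to quantum limits, that is, to weak limits of the measures $|\varphi_j|^2d\mathrm{vol}$, where the $\varphi_j$ are normalized Laplace eigenfunctions whose eigenvalues tend to infinity.

\begin{corollary}\label{quantum}
If $N=3$ and $M$ contains no closed immersed totally geodesic surface, then no quantum limit is carried by a set of Hausdorff dimension less than $3$.
\end{corollary}

Our proofs use constant curvature in an essential way, and we do not treat variable curvature.

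The paper is organized as follows. Section~\ref{slines} states a projection theorem for measures on the space of lines. Section~\ref{shoro} states a rigidity theorem for the conditional measures of $\nu$ on horospheres. In Section~\ref{sobs} we combine the two to prove the results above, and Section~\ref{sex} shows that the thresholds are sharp. The projection theorem is proved in Sections~\ref{slow} and~\ref{sac}, and the rigidity theorem in Section~\ref{srig}.

\section{Projections of measures on the space of lines}\label{slines}
For a measure $\lambda$ we put $\dim\lambda=\inf\{\dim_HB:\lambda(B)>0\}$. We write $f\lambda$ for its image under a map $f$. In particular, $2^i\lambda$ and $\lambda+p$ are images under a dilation and a translation. For a linear subspace $U\subset\R^D$, $\pi_U$ is the orthogonal projection \emph{with kernel} $U$. We denote by $\D_n$ the partition into dyadic cubes of side $2^{-n}$, and by $H_n(\lambda)$ the entropy in base $2$ of a probability measure $\lambda$ with respect to $\D_n$. By Fatou's lemma,
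\begin{equation}\label{fatou}\liminf_n H_n(\lambda)/n\geq\dim\lambda.\end{equation}

We use Furstenberg's CP-distributions \cite{Fu,HS}. The unit cube is identified with $(\{0,1\}^D)^\N$ by binary expansions, so that dyadic cubes are cylinders, and it carries the product topology. For a Radon measure $\theta$, let $\theta^{z,i}$ be $\theta$ conditioned on the cube of $\D_i$ containing $z$ and rescaled to the unit cube. Put $T(\mu,z)=(\mu^{z,1},2z\bmod1)$.

\begin{definition}
A CP-distribution is a $T$-invariant law $P$ of a pair $(\mu,z)$ such that, given the probability measure $\mu$, the point $z$ has law $\mu$. Its projection exponents are
\[\beta_P(U)=\lim_{n\to\infty}\frac1n\int H_n(\pi_U\mu)\,dP.\]
A measure $\theta$ generates $P$ at $z$ if the sequence $(\theta^{z,i},2^iz\bmod1)$ equidistributes for $P$.
\end{definition}

The limit exists by Lemma~\ref{basic}. Almost all ergodic components of a CP-distribution are CP-distributions \cite{Fu,HS}, and $\beta_P$ is the average of their exponents.

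For $\theta$-almost every $z$, a distribution generated at $z$ is a CP-distribution. Indeed, for a continuous function $F$ and a cylinder $C$, the averages of $F(\theta^{z,i})\big(1_C(2^iz\bmod 1)-\theta^{z,i}(C)\big)$ tend to zero by the law of large numbers for martingale differences. This gives the conditional law of $z$. Then $T$ is continuous almost everywhere, which gives invariance.

We identify $z=(x,y)\in\R^k\times\R^k$ with the line $\{(x+ty,t):t\in\R\}$ of $\R^{k+1}$.

\begin{theorem}\label{lines}
Let $\theta$ be a finite measure on $\R^{2k}$ which generates a distribution $P_z$ at almost every $z$. Let $\sigma$ be the image of $\theta\otimes\Leb$ under $(x,y,t)\mapsto(x+ty,t)$. In the following hypotheses, $\beta$ denotes the exponents of almost every ergodic component of almost every $P_z$.
\begin{enumerate}[(i)]
\item If $\dim W+\beta(W\times W)\geq\alpha>0$ for every subspace $W\subset\R^k$, then $\dim\sigma\geq1+\alpha$.
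\item If $\dim W+\beta(W\times W)>k$ for every subspace $W\subsetneq\R^k$, and $\beta$ is positive on all hyperplanes of $\R^{2k}$, then $\sigma$ is absolutely continuous.
\end{enumerate}
\end{theorem}

A translation of $\theta$ changes $\sigma$ by an affine bijection, so it does not affect these conclusions. We can therefore check the hypothesis of generation with the next lemma, a device taken from \cite{Ho1}. We write $[\lambda]$ for the normalized restriction of $\lambda$ to $[0,1)^D$.

\begin{lemma}\label{translate}
Let $\theta$ be a Radon measure on $\R^D$. Suppose that for $\theta$-almost every $z$ there are probability measures $\lambda_i$, with uniformly bounded supports and proportional to $2^i(\theta-z)$ on $[-1,1]^D$, which equidistribute for a law $\Lambda_z$. Suppose that $0$ is in the support of $\Lambda_z$-almost every measure. Then, for Lebesgue-almost every $\omega$ and $\theta$-almost every $z$, the measure $\theta+\omega$ generates at $z+\omega$ the law of $([\lambda+p],p)$, where $(\lambda,p)$ has law $\Lambda_z\otimes\Leb_{[0,1)^D}$.
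\end{lemma}
\begin{proof}
Fix $z$. For a bounded sequence $c_i$ and a non-trivial character $e$ of the torus, the functions $\omega\mapsto c_ie(2^i(z+\omega))$ are orthogonal, so their averages tend to zero almost everywhere. Hence, for almost every $\omega$, the sequence $(\lambda_i,2^i(z+\omega)\bmod1)$ equidistributes for $\Lambda_z\otimes\Leb$. The map $(\lambda,p)\mapsto([\lambda+p],p)$ is continuous almost everywhere, because for almost every $p$ the measure $\lambda+p$ charges no dyadic hyperplane. We conclude by Fubini's theorem.
\end{proof}

\section{Measures on horospheres}\label{shoro}
Put $d=N-1$ and $\partial\Hy^N=\R^d\cup\{\infty\}$. A $k$-sphere is the boundary of a totally geodesic subspace of dimension $k+1$. The full isometry group $G$ of $\Hy^N$ is identified with the frame bundle, in such a way that the geodesic of the frame $g$ goes from $g(\infty)$ to $g(0)$. The frame flow is $g\mapsto ga_t$, where $a_t(x)=e^{-t}x$. We put $a=a_{\ln2}$. Let $\hat\nu$ be the lift of $\nu$ to $\Gamma\backslash G$ which is uniform on the fibres. The words ``almost every $g$'' refer to $\hat\nu$ or to its lift to $G$.

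The lift of $\nu$ to $T^1\Hy^N$ is $\theta\otimes dt$, where $\theta$ is a $\Gamma$-invariant ergodic Radon measure on the space of oriented geodesics. Disintegrate it over the backward endpoint:
\[\theta=\int\theta^\xi\,d\bar\theta(\xi).\]
Here $\bar\theta$ is a finite measure and $\theta^\xi$ is a Radon measure on $\partial\Hy^N\setminus\{\xi\}$. We put $\mu_g^+=g^{-1}\theta^{g(\infty)}$. Up to a scalar, this is the conditional measure of $\nu$ on the unstable horosphere, viewed on $\R^d$.

More generally, a frame $g$ gives coordinates $(u,w)$ for the geodesic from $g(w/|w|^2)$ to $g(u)$. Thus $\mu_g^+$ is the conditional measure on $\{w=0\}$, and we let $\mu_g^-$ be the conditional measure on $\{u=0\}$. For almost every $g$, both have $0$ in their support and, up to scalars,
\begin{equation}\label{scal}\mu^+_{ga^i}=2^i\mu^+_g,\qquad\mu^-_{ga^{-i}}=2^i\mu^-_g.\end{equation}

We use two classical facts.
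\begin{enumerate}[(F1)]
\item Almost surely, $\mu_g^+$ and $\mu_g^-$ are exact dimensional of dimension $h$. This is the formula of Ledrappier and Young \cite{LY}, all non-zero Lyapunov exponents being $\pm1$.
\item There is an increasing sequence of sets $E\subset\partial\Hy^N$, of upper box dimension at most $h$, whose union contains both endpoints of $\theta$-almost every geodesic.
\end{enumerate}
For (F2), recall that by the Brin--Katok theorem \cite{BK} a typical Bowen ball of length $t$ has measure at least $e^{-ht-o(t)}$. Its forward endpoints lie in a ball of radius $O(e^{-t})$. So the forward marginal of $\theta$, restricted to a relatively compact open set, has upper local dimension at most $h$ almost everywhere. The same holds backwards, and (F2) follows from Egorov's theorem.

The next theorem says that the dimension of $\mu_g^\pm$ cannot be concentrated along a subspace, unless a totally geodesic subspace is responsible.

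\begin{theorem}\label{rigid}
Suppose that $h>0$, and put $k=\kappa-1$. For $g$ in a set of full measure, the following hold.
\begin{enumerate}[(i)]
\item The supports of $\mu_g^+$ and $\mu_g^-$ span the same subspace $S_g\subset\R^d$, which has dimension $k$. The sphere $\Sigma_g=g(S_g\cup\{\infty\})$ takes only countably many values.
\item For every subspace $V\subset\R^d$,
\[\dim\pi_V\mu_g^\pm\geq h\Big(1-\frac{\dim V}{k}\Big).\]
\end{enumerate}
\end{theorem}

Notice that $\Sigma_g$ is the smallest sphere containing $g(\infty)$ and the support of $\theta^{g(\infty)}$. It is therefore a function of the backward endpoint of the geodesic. By symmetry it is also a function of the forward endpoint.

\section{The observation of the position}\label{sobs}
In this section we deduce the principal results from Theorems~\ref{lines} and~\ref{rigid}. Suppose first that $h>0$. Let $\theta_g$ be the restriction of $\theta$ to the geodesics whose sphere is $\Sigma_g$, written in the coordinates $(u,w)$ of $g$. It lives on $S_g\times S_g$. By the last remark, its conditional measures on the two axes are still $\mu^\pm_g$.

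Let $\chi\geq0$ be a continuous, radial, radially non-increasing function on $\R^d$, with compact support and equal to $1$ on a ball around $0$. We use countably many such functions, with arbitrarily large balls. We write $\mu^\chi=\chi\mu/\mu(\chi)$.

\begin{lemma}\label{product}
For almost every $g$, the probability measures $\lambda_i$ proportional to $\chi(u)\chi(w)\,(2^i\theta_g)$ equidistribute. The limit law is carried by products $(\mu_{g'}^+)^\chi\otimes(\mu_{g''}^-)^\chi$, with $g'$ and $g''$ in any prescribed set of full measure.
\end{lemma}
\begin{proof}
Let $\lambda_{g,r}$ be the law of $(u,w/r)$ under the normalization of $\chi(u)\chi(w/r)\theta_g$. Let $e(g,r)$ be the distance, in a bounded metric for the weak topology, from $\lambda_{g,r}$ to the product of $(\mu_g^+)^\chi$ with the second marginal of $\lambda_{g,r}$.

The weight $\chi(w/r)$ is an average of indicators of sets $\{|w|<r'\}$. On the round sphere, such a set is a ball of radius comparable to $r'$ whose centre is within $O(r'^2)$ of $g(\infty)$. The differentiation theorem for Radon measures holds for these nearly centred balls \cite{Mo}. Apply it to $\bar\theta$ and to the functions $\xi\mapsto\theta^\xi(\varphi)$, for a countable dense family of test functions $\varphi$. It shows that the conditional measures converge in mean, on these balls, to the one at $w=0$. Hence $e(g,r)\to0$ as $r\to0$, for almost every $g$. By the theorems of Egorov and Birkhoff,
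\[\frac1n\sum_{i<n}e(ga^i,4^{-i})\longrightarrow0\quad\text{almost everywhere.}\]

The measure $\theta_{ga^i}$ is the image of $\theta_g$ under $(u,w)\mapsto(2^iu,2^{-i}w)$, so $\lambda_{ga^i,4^{-i}}=\lambda_i$. The symmetric argument identifies the second marginal of $\lambda_i$. Thus the distance from $\lambda_i$ to $(\mu^+_{ga^i})^\chi\otimes(\mu^-_{ga^{-i}})^\chi$ tends to zero in Ces\`aro mean.

Bourgain's double recurrence theorem \cite{Bou} states that $\frac1n\sum_{i<n}F(ga^i)F'(ga^{-i})$ converges almost everywhere for bounded measurable $F$ and $F'$. So these products equidistribute. By Birkhoff's theorem, the two factors in the limit have the laws of $(\mu^\pm)^\chi$ under the ergodic component of $g$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
By (F2), $\Pi_*\nu$ is carried by a set of packing dimension at most $1+2h$. By ergodicity, it is also carried by the image in $M$ of a totally geodesic subspace of dimension $\kappa$. This gives the upper bound for the upper local dimension. It remains to prove $\dim\Pi_*\nu\geq\min\{1+2h,\kappa\}$ and absolute continuity. As $\Pi_*\nu$ is an average of length measures, $\dim\Pi_*\nu\geq1$, which settles the case $h=0$.

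Suppose that $h>0$. Fix one of the countably many spheres $\Sigma$ and restrict $\theta$ to the corresponding geodesics. In the Klein model of the subspace bounded by $\Sigma$, geodesics are segments of lines in $\R^{k+1}$. Their space is covered by countably many charts $z=(x,y)$ as in Section~\ref{slines}, and arc length is equivalent to $dt$. So it suffices to check the hypotheses of Theorem~\ref{lines} in one chart.

Take a typical $z$ and a typical frame $g$ on this geodesic. Let $J:S_g\times S_g\to\R^k\times\R^k$ be the derivative at $0$ of $(u,w)\mapsto(x,y)$. Then $J=J_1\otimes J_2$, with $J_1\in GL_2(\R)$ and $J_2:S_g\to\R^k$ an isomorphism. Indeed, for the vertical diameter we have $(x,y)=(u+w,u-w)$ to first order. The general case follows because isometries are projective maps, and the tangent space to the space of projective lines at a plane $\ell\subset\R^{k+2}$ is $\ell^*\otimes(\R^{k+2}/\ell)$. In particular, $J$ preserves the family of subspaces of the form $W\times W$.

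We transport the measures $\lambda_i$ of Lemma~\ref{product}, with $\chi$ wide enough, by the rescaled changes of coordinates, which converge to $J$. By Lemma~\ref{translate}, a translate of $\theta$ generates a distribution at almost every point. This distribution, and hence almost all its ergodic components, is carried by measures that are absolutely continuous with respect to a translate of some $J(\lambda^+\otimes\lambda^-)$. Here $\lambda^+$ and $\lambda^-$ live on $S_g$ and satisfy the inequalities of Theorem~\ref{rigid}(ii).

The dimension of a product is at least the sum of the dimensions. So \eqref{fatou} gives, for $\dim W=j$,
\[j+\beta(W\times W)\geq\frac jk\,k+\Big(1-\frac jk\Big)2h.\]
This is at least $\min\{2h,k\}$, and it exceeds $k$ if $2h>k$ and $j<k$. Moreover, the image of $\lambda^+\otimes\lambda^-$ under a non-zero linear form on $S_g\times S_g$ is a convolution in which one factor has dimension at least $h/k$. Hence $\beta\geq h/k$ on hyperplanes. Theorem~\ref{lines} applies, and $k+1=\kappa$.
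\end{proof}

\begin{proof}[Proof of Corollary~\ref{large}]
By (F1) and Theorem~\ref{rigid}(i), $h\le\kappa-1$. Thus $\kappa=N$, and $1+2h>2N-3\geq N$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{rec}]
The measure $\nu$ is ergodic with positive entropy, and $\theta$ is equivalent to a product of two fully supported measures on $\partial\Hy^N$ \cite{PPS}. So $S_g=\R^d$ and $\kappa=N$.

A vector $(p,v)$ is called multiple if $\Pi(\Psi_t(p,v))=p$ for some $t>0$. By \cite[Theorem~1.4]{Ro}, the lower and upper limits in the statement are the lower and upper local dimensions of $\Pi_*\nu$ at $p$, minus one. This holds at almost every non-multiple vector for which the lower local dimension exceeds $1$. In view of Theorem~\ref{main}, we only have to show that the multiple vectors form a null set, a point left open in \cite{Ro}.

Almost every geodesic $c$ is not closed. If $c(t)=c(t')$ with $t\neq t'$, the two velocities are then different. They are not opposite either, since otherwise the velocity would vanish at time $(t+t')/2$. Such pairs $(t,t')$ are therefore isolated, hence countable. We conclude by invariance and Fubini's theorem.
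\end{proof}

\begin{proof}[Proof of Corollary~\ref{quantum}]
By \cite{AN}, a quantum limit is the projection of an invariant measure of entropy at least $(N-1)/2=1$. The ergodic components with $h\geq1$ thus have positive weight. By Theorem~\ref{main}, it suffices to show that they have $\kappa=3$.

Otherwise $\kappa=2$ and $h=1$. Lift the component to the frames with $S_g=\R\times\{0\}$. Its conditional measures along the two corresponding one-parameter unipotent groups have dimension $1$. Maximal entropy contribution implies invariance \cite[Theorems~7.6 and~7.9]{EL}, so the lift is invariant under the copy of $PSL_2(\R)$ that they generate. It is carried by countably many orbits of this group. One of them has finite volume, and it gives a closed totally geodesic surface.
\end{proof}

\section{Examples}\label{sex}
\subsection{Totally geodesic submanifolds}
Let $\nu$ be the Liouville measure of a closed totally geodesic submanifold of dimension $q$, with $2\le q<N$. Then $h=q-1$ and $\kappa=q$, and the dimension drops from $2q-1$ to $q$. For $q=N-1$, this shows that the threshold $N-2$ of Corollary~\ref{large} is sharp.

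\subsection{The critical case}
On compact negatively curved surfaces, there are ergodic measures of dimension $2$ with singular projection \cite{HJJL}. Hence absolute continuity can fail in Theorem~\ref{main} when $1+2h=\kappa$.

\section{Lower bound of the dimension}\label{slow}
Let $(\mu,z)$ be distributed according to a CP-distribution $P$ on $\R^D$, and put $\beta=\beta_P$. For a random vector $X$, we write $X_n$ for the cube of $\D_n$ containing it. Entropies of functions of $z$ are always conditioned on $\mu$. Thus $h_U(n):=H((\pi_Uz)_n)=\int H_n(\pi_U\mu)\,dP$.

We often use that an entropy at level $n$ changes by $O(1)$ under a translation, under a map with bounded bi-Lipschitz constant, or under a perturbation of size $O(2^{-n})$. In this section the constants in $O(1)$ depend only on $D$.

\begin{lemma}\label{basic}
The limit $\beta(U)$ exists and is lower semicontinuous in $U$. For all $L,m\geq0$,
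\begin{equation}\label{incr}
h_U(m)-O(1)\le h_U(L+m)-h_U(L)\le m\beta(U)+O(1).
\end{equation}
We have $\beta(U\cap V)+\beta(U+V)\le\beta(U)+\beta(V)$. If $U\subset V$, then $0\le\beta(U)-\beta(V)\le\dim(V/U)$.
\end{lemma}
\begin{proof}
Put $\Delta(L)=H((\pi_Uz)_{L+m}\mid(\pi_Uz)_L)$. Conditioning also on $z_i$ and using invariance, we get $\Delta(L+i)\geq\Delta(L)-O(1)$. This gives the first inequality of \eqref{incr}. It also gives the second, with $\liminf h_U(n)/n$ in place of $\beta(U)$. The case $L=0$ then shows that the limit exists. Semicontinuity follows, since $h_U(m)=h_V(m)+O(1)$ when $\|\pi_U-\pi_V\|\le2^{-m}$.

For any bounded random vector $X$, the pair $(\pi_UX,\pi_VX)$ determines $\pi_{U\cap V}X$, and each of its members determines $\pi_{U+V}X$. Submodularity of entropy gives
\begin{equation}\label{submod}
\begin{split}H((\pi_UX)_n)+H((\pi_VX)_n)\geq{}& H((\pi_{U\cap V}X)_n)+H((\pi_{U+V}X)_n)\\&-O(1+|\log\delta|),\end{split}
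\end{equation}
where $\delta\le1$ is a lower bound for the non-zero sines of the principal angles between $U$ and $V$. This proves the inequality for $\beta$. The last assertion is clear.
\end{proof}

The next lemma is a uniform version of the local entropy averages of Hochman and Shmerkin \cite{HS}.

\begin{lemma}\label{frostman}
Let $\theta$ be a probability measure on the unit cube which generates $P_z$ at almost every $z$. Let $\V$ be a compact set of subspaces, let $b\in\R$ and let $\eps>0$. Up to a null set, $\{z:\beta_{P_z}>b\text{ on }\V\}$ is an increasing union of sets $A$, each of which has the following property for some $\eta,C>0$. Let $0\le i\le n$, $Q\in\D_i$ and $V\in\V$. Let $Z\subset Q$ satisfy
\begin{equation}\label{tube}|\pi_V(z-z')|\le\eta|z-z'|+2^{-n}\qquad(z,z'\in Z).\end{equation}
Then the cubes of $\D_n$ meeting $A\cap Z$ have total mass at most $C2^{\eps n-b(n-i)}\theta(Q)$.
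\end{lemma}
\begin{proof}
We may assume $b\geq0$. The function
\[\psi_{U,l}(\mu,z)=-\log_2\mu\{z':|\pi_U(z-z')|\le4\sqrt D\,2^{-l}\}\]
is non-negative and lower semicontinuous. By Jensen's inequality, its integral for a CP-distribution is at least $h_U(l)-O(1)$.

Suppose that $\beta_{P_z}>b$ on $\V$. By compactness, there is a finite list of pairs $(U,l)$, with $U$ in a fixed countable dense set, such that $\int\psi_{U,l}\,dP_z>bl$ and the balls $\{V:\|\pi_V-\pi_U\|<2^{-l}\}$ cover $\V$. Approximating $\psi_{U,l}$ from below by continuous functions, we find an integer $C'$ such that, for every pair of the list and all $i\le n$,
\begin{equation}\label{sums}\sum_{j=i}^{n-l}\psi_{U,l}(T^j(\theta,z))\geq l\big(b(n-i)-\eps n-C'\big).\end{equation}
There are countably many choices for the list and $C'$, and the required property is stable under finite unions. So it suffices to treat the set $A$ defined by \eqref{sums} for one choice. Let $\eta$ be the least $2^{-l}$ of the list. Given $V$, choose a pair $(U,l)$ whose ball contains it.

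For $i\le j\le n-l$, let $q_j(z)$ be the proportion of the mass of the level $j$ cube of $z$ that is carried by the cubes of level $j+l$ meeting $Z$. If $z\in Z$, then \eqref{tube} gives $-\log_2q_j(z)\geq\psi_{U,l}(T^j(\theta,z))$.

Let $j$ run over one residue class modulo $l$ in $[i,n-l]$, with last element $j_1$. Summing one level at a time, from the finest to the coarsest, we obtain
\[\sum_{Q'}\frac{\theta(Q')}{\prod_jq_j(Q')}\le\theta(Q),\]
where $Q'$ runs over the cubes of level $j_1+l$ which have positive mass and meet $Z$. By \eqref{sums}, every $z\in A\cap Z$ satisfies $\prod_jq_j(z)\le2^{C'+\eps n-b(n-i)}$ for at least one residue class. Summing over the classes gives the result with $C=l2^{C'}$.
\end{proof}

Taking $i=0$, we see that
\begin{equation}\label{dimbeta}\dim\pi_V\theta\geq\operatorname*{ess\,inf}_z\beta_{P_z}(V).\end{equation}
If $P$ is ergodic, then $P$-almost every $\mu$ generates $P$ almost everywhere. For such a $\mu$ and any $\delta>0$, there are thus $A$ and $C$ with
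\begin{equation}\label{unif}
\mu(A)>1-\delta^2,\qquad\mu(A\cap\pi_V^{-1}B(y,r))\le Cr^{\min_\V\beta-\delta}
\end{equation}
for all $V\in\V$, all $y$ and all $r\le1$.

Call a subspace $F$ \emph{critical} if $\beta(K)>\beta(F)$ for every $K\subsetneq F$, and $\beta(V)+\dim(V/F)>\beta(F)$ for every $V\supsetneq F$. In the plane, the next proposition is a theorem of Wu \cite{Wu}, and the proof follows his idea of comparing nearby projections. See \cite{LPZ} for a use of that idea in higher dimensions.

\begin{proposition}\label{countable}
If $P$ is ergodic, there are at most countably many critical subspaces.
\end{proposition}

We need Hochman's inverse theorem. A probability measure $\lambda$ is called $(V,\eps,l)$-saturated if $H_l(\lambda)\geq H_l(\pi_V\lambda)+(\dim V-\eps)l$.

\begin{theorem}[{\cite[Theorem~2.8]{Ho2}}]\label{hochman}
Given $q,R,\eps$ and $l$, there is $\delta>0$ such that the following holds for large $m$. Let $X$ and $Y$ be probability measures on $[-R,R]^q$ with $H_m(X*Y)<H_m(X)+\delta m$. Choose $i$ uniformly in $\{0,\dots,m\}$, and $x$ and $y$ with laws $X$ and $Y$. Then there are subspaces $V_0,\dots,V_m$ such that, with probability greater than $1-\eps$, the measure $X^{x,i}$ is $(V_i,\eps,l)$-saturated and $Y^{y,i}$ gives mass at least $1-\eps$ to the $\eps$-neighbourhood of a translate of $V_i$.
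\end{theorem}

\begin{proof}[Proof of Proposition~\ref{countable}]
A function on a separable metric space has countably many strict local minima. So it suffices to prove that a critical subspace $F\neq\{0\},\R^D$ is a strict local minimum of $\beta$.

Put $b=\beta(F)$. By semicontinuity and compactness, there is $c>0$ such that $\beta(K)\geq b+4c$ for $K\subsetneq F$, and $\beta(V)+\dim(V/F)\geq b+4c$ for $V\supsetneq F$. Write $z=(x,y)\in F^\perp\times F$. A subspace $F'\neq F$ close to $F$ is the kernel of $x+2^{-L}By$, where $L$ is a large integer and $B:F\to F^\perp$ satisfies $1/2<\|B\|\le1$. Let $X^i$ be the conditional law of $2^ix\bmod1$ given $(\mu,x_i)$. Let $Y$ be the conditional law of $By$ given $(\mu,x_L)$. We take $L\geq m$.

\emph{Step 1: $Y$ has entropy.} There is a hyperplane $K$ of $F$ such that $\pi_Kz$ is an $O(1)$-Lipschitz function of $(x,By)$. By \eqref{incr},
\[H(z_m\mid x_L)=H(z_m)+h_F(L-m)-h_F(L)+O(1)\geq H(z_m)-bm-O(1).\]
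Consequently,
\[\E H_m(Y)\geq H(z_m\mid x_L)-H(z_m\mid(\pi_Kz)_m)-O(1)\geq h_K(m)-bm-O(1).\]
By \eqref{unif}, this is at least $3cm$ for large $m$, uniformly in $K$. So $H_m(Y)\geq2cm$ with probability at least $c_1=c/(2D)$.

\emph{Step 2: $X^i$ is rarely saturated.} The measure $X^i$ is an average, over $z_i$, of the conditional laws given $(\mu,z_i,x_i)$. Up to translation, each of these is the image under $\pi_F$ of $\mu^{z,i}$ conditioned on one of $O(1)$ sets. This set has mass at least $\delta$, except with probability $O(\delta)$. We apply \eqref{unif} to $\mu^{z,i}$, whose law does not depend on $i$, and then use concavity of entropy. As $\delta$ is arbitrary, we find that
\[H_l(X^i)\geq(b-o(1))l,\qquad H_l(\pi_VX^i)\geq(b+3c-\dim V)l\]
for all non-zero $V\subset F^\perp$, with probability tending to $1$ as $l\to\infty$, uniformly in $i$.

By \eqref{incr}, $\E H_l(X^i)\le bl+O(1)$. So $H_l(X^i)/l\to b$ in probability, uniformly in $i$. Hence the probability that $X^i$ is $(V,c,l)$-saturated for some $V\neq\{0\}$ tends to zero, uniformly in $i$.

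\emph{Step 3: convolution increases entropy.} Choose $\eps<c$ so small that the following holds for large $m$: if a proportion $1-2\eps$ of the components $Y^{y,i}$, $i\le m$, give mass $1-\eps$ to a ball of radius $\eps$, then $H_m(Y)<2cm$. This is possible because $H_m(Y)/m$ is the average of $H_{l'}(Y^{y,i})/l'$ up to $O(l'/m)$, and we can take $l'=\lfloor\log_2(1/\eps)\rfloor$.

Next choose $l$ so that the probability in Step 2 is below $\eps c_1/2$. A random level $i$ component of $X^L$ has the law of $X^{L+i}$. By Markov's inequality, there is probability at least $c_1/2$ that $H_m(Y)\geq2cm$ and that at most a proportion $\eps$ of the components of $X^L$ are saturated along a non-zero subspace. On this event, Theorem~\ref{hochman} gives $H_m(X^L*Y)\geq H_m(X^L)+\delta m$.

In all cases $H_m(X^L*Y)\geq H_m(X^L)-O(1)$. Also $\E H_m(X^L)\geq h_F(m)-O(1)$, by \eqref{incr}. So there is $c_2>0$ such that, for all large $m$, all $L\geq m$ and all $B$,
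\[\E H_m(X^L*Y)\geq(b+c_2)m.\]

\emph{Step 4: conclusion.} Fix a large $m$. The mutual information of $x_{L+m}$ and $y_m$ given $x_L$ equals $H(y_m\mid x_L)-H(y_m\mid x_{L+m})$, which tends to zero as $L\to\infty$ by monotonicity. Given $x_L$, these two variables take a number of values bounded in terms of $m$. By Pinsker's inequality, making them conditionally independent changes the conditional entropy of any function of them by $o(1)$. Since $x+2^{-L}By=x+O(2^{-L})$, we get for large $L$
\begin{align*}
h_{F'}(L+m)-h_{F'}(L)&=H((x+2^{-L}By)_{L+m}\mid x_L)+O(1)\\
&\geq\E H_m(X^L*Y)-O(1)\geq(b+c_2)m-O(1).
\end{align*}
By \eqref{incr}, $\beta(F')\geq b+c_2-O(1/m)>b$.
\end{proof}

Now let $D=2k$, $p_t(x,y)=x+ty$ and $U_t=\ker p_t$.

\begin{lemma}\label{pencil}
Let $P$ be ergodic. For all $t$ outside a countable set, there is $W\subset\R^k$ with $\beta(U_t)\geq\dim W+\beta(W\times W)$. If $\beta$ satisfies the hypotheses of Theorem~\ref{lines}(ii), then for these $t$ we have $\beta(U_t)=k$, and $\beta>k$ on the hyperplanes of $U_t$.
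\end{lemma}
\begin{proof}
For a subspace $F$, call $s$ regular if $\dim(F\cap U_s)$ is minimal. All but finitely many $s$ are regular, and $F\cap U_s$ is continuous at regular values. By Proposition~\ref{countable}, we may assume that $t$ is regular for every critical subspace.

Take $K\subset U_t$ minimal with $\beta(K)=\beta(U_t)$. Take $F\supset K$ maximal with $\beta(F)+\dim(F/K)=\beta(K)$. Then
\begin{equation}\label{between}\beta(F_0)=\beta(K)-\dim(F_0/K)\qquad\text{whenever }K\subset F_0\subset F.\end{equation}
In particular $F\cap U_t=K$.

We check that $F$ is critical. The condition on larger subspaces holds by maximality. Let $F_1$ be a hyperplane of $F$. If $F_1\supset K$, then $\beta(F_1)=\beta(F)+1$. Otherwise $F_1+K=F$, and submodularity gives $\beta(F_1)-\beta(F)\geq\beta(F_1\cap K)-\beta(K)>0$.

Let $W$ be spanned by the vectors $y$ such that $(-sy,y)\in F$ for some regular $s\neq t$. Put $F_0=F\cap(W\times W)$. By continuity at $t$, we have $K\subset F_0$. Since $p_t(-sy,y)=(t-s)y$, we have $p_tF_0=W$. So \eqref{between} gives
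\[\beta(W\times W)\le\beta(F_0)=\beta(U_t)-\dim W.\]

Under the hypotheses of (ii), the inequality $\beta(U_t)\le k$ forces $W=\R^k$ and $\beta(U_t)=k$. Then $\beta(F_0)=0$, so $F_0=\R^{2k}$ and $K=U_t$. The minimality of $K$ gives the last claim.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{lines}(i)]
We may assume that $\theta$ lives on the unit cube. By Lemma~\ref{pencil} and Fubini's theorem, for almost every $t$ we have $\beta_{P_z}(U_t)\geq\alpha$ for almost every $z$. By \eqref{dimbeta}, $\dim p_t\theta\geq\alpha$. If a subset of $\R^{k+1}$ has Hausdorff dimension less than $1+\alpha$, then almost all its horizontal slices have dimension less than $\alpha$. It is therefore $\sigma$-null.
\end{proof}

\section{Absolute continuity}\label{sac}
The strict inequality in Lemma~\ref{pencil} means that few of the lines through a point are orthogonal to a given frequency. We turn this into almost orthogonality, in the spirit of Tsujii's transversality argument \cite{Ts}.

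\begin{proof}[Proof of Theorem~\ref{lines}(ii)]
Again let $\theta$ be a probability measure on the unit cube. By Lemma~\ref{pencil}, almost every $t_0$ has the following property: for almost every $z$, we have $\beta_{P_z}(U_{t_0})=k$, and $\beta_{P_z}>k$ on the compact set of hyperplanes of $U_{t_0}$.

Fix such a $t_0$. By semicontinuity and Lemma~\ref{frostman}, $\theta$ is carried by countably many sets $A$, each with a constant $c>0$ and a bounded open interval $I\ni t_0$ for which the following estimates hold. For $t\in I$, $i\le n$, $Q\in\D_i$ and $v\in\R^k$,
\begin{equation}\label{ac1}
\theta\big(A\cap Q\cap\{|p_tz-v|\le2^{-n}\}\big)\lesssim2^{cn/6-k(n-i)}\theta(Q).
\end{equation}
For a unit vector $e\in\R^k$ and $v'\in\R$, let $Z=\{|p_tz-v|\le2^{-i},\ |e\cdot y-v'|\le2^{-i}\}$. Then
\begin{equation}\label{ac2}
\sum_{Q\in\D_i,\ Q\cap A\cap Z\neq\emptyset}\theta(Q)\lesssim2^{-(k+c)i}.
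\end{equation}
Indeed, for $t$ close to $t_0$, each of these tubes is a union of boundedly many sets satisfying \eqref{tube}, with $V=U_{t_0}$ or $V=U_{t_0}\cap\{e\cdot y=0\}$ respectively.

Let $\theta_A$ be the restriction of $\theta$ to $A$. The Fourier transform of $p_t\theta_A$ is $\xi\mapsto\widehat{\theta_A}(\xi,t\xi)$. We claim that, for $R=8^i$,
\begin{equation}\label{claim}
\int_I\int_{R/8\le|\xi|\le R}|\widehat{\theta_A}(\xi,t\xi)|^2\,d\xi\,dt\lesssim2^{-ci/2}.
\end{equation}
We use the following standard estimate. If a complex measure $\lambda$ on $\R^{2k}$ is supported in a ball of radius $O(\rho)$, then
\begin{equation}\label{const}
|\widehat\lambda(\zeta+\zeta')|^2\lesssim(1+\rho|\zeta'|)^{2k+1}\int|\widehat\lambda(\zeta+v/\rho)|^2\frac{dv}{(1+|v|)^{2k+1}}.
\end{equation}
It follows by multiplying $\lambda$ by a smooth bump equal to $1$ on the ball and using the Cauchy--Schwarz inequality.

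Let $\xi_0$ run over a $2^i$-net of the annulus, and $t_1$ over a $4^{-i}$-net of $I$. If $|\xi-\xi_0|\le2^i$ and $t=t_1+s$ with $|s|\le4^{-i}$, then $(\xi,t\xi)$ is within distance $1$ of $(\xi,t_1\xi+s\xi_0)$. Let $\varphi$ and $\varphi_1$ be non-negative Schwartz functions on $\R^k$ and $\R$, at least $1$ on the unit ball, with compactly supported Fourier transforms. Put
\[\mathcal J(\lambda)=\iint\varphi(2^{-i}(\xi-\xi_0))\,\varphi_1(4^is)\,|\widehat\lambda(\xi,t_1\xi+s\xi_0)|^2\,d\xi\,ds.\]
By \eqref{const} with $\rho=1$, it suffices to bound $\sum_{\xi_0,t_1}\mathcal J(\lambda)$ uniformly over the products $\lambda$ of $\theta_A$ with a character.

Write $\lambda=\sum\lambda_Q$, over the cubes $Q\in\D_i$ with $\theta_A(Q)>0$. In the Hermitian form $\mathcal J$, the measures $\lambda_Q$ and $\lambda_{Q'}$ are orthogonal unless there are $z\in Q$ and $z'\in Q'$ with
\[|p_{t_1}(z-z')|\lesssim2^{-i}\qquad\text{and}\qquad\Big|\frac{\xi_0}{|\xi_0|}\cdot(y-y')\Big|\lesssim2^{-i}.\]
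In that case their scalar product has modulus at most
\[\frac{\theta(Q')}{2\theta(Q)}\mathcal J(\lambda_Q)+\frac{\theta(Q)}{2\theta(Q')}\mathcal J(\lambda_{Q'}).\]
So \eqref{ac2} gives
\begin{equation}\label{orth}\mathcal J(\lambda)\lesssim2^{-(k+c)i}\sum_Q\frac{\mathcal J(\lambda_Q)}{\theta(Q)}.\end{equation}

In $\mathcal J(\lambda_Q)$ we remove the shift $\zeta'=(0,s\xi_0)$ by using \eqref{const} with $\rho=2^{-i}$. As $\rho|\zeta'|\le4^i|s|$, the loss is absorbed by $\varphi_1$. Integrating in $s$ and summing over $\xi_0$, we get
\[\sum_{\xi_0}\mathcal J(\lambda_Q)\lesssim4^{-i}\sup_{\zeta\in\R^{2k}}\int\varphi(\xi/R)\,|\widehat{\lambda_Q}((\xi,t_1\xi)+\zeta)|^2\,d\xi.\]
Expanding the square, we bound the last integral by a constant times
\[R^k\,(\theta_A\otimes\theta_A)\{(z,z')\in Q^2:|p_{t_1}(z-z')|\lesssim1/R\}.\]
By \eqref{ac1} with $n=3i$, this is $O(2^{ki+ci/2}\theta(Q)^2)$. We insert this in \eqref{orth} and sum over the $O(4^i)$ values of $t_1$. This proves \eqref{claim}.

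Summing \eqref{claim} over $i$ shows that $p_t\theta_A$ has an $L^2$ density for almost every $t\in I$. Now let $B\subset\R^{k+1}$ be a Borel set of volume zero, and put $\mathcal B=\{(z,t):(p_tz,t)\in B\}$. We have shown that $\mathcal B$ meets each rectangle $A\times I$ in a null set.

Suppose that $\mathcal B$ has positive measure. Then we can choose $t_0$ as above which is a density point of the section $\mathcal B_z$ for a set of $z$ of positive measure. One of the sets $A$ meets this set in positive measure, so $\mathcal B\cap(A\times I)$ is not null. This contradiction shows that $\sigma(B)=0$.
\end{proof}

\section{Rigidity of the measures on horospheres}\label{srig}
We now prove Theorem~\ref{rigid}. Although $\theta$ need not be a product, (F1) and (F2) force the conditional measures of different backward endpoints to overlap at small scales. We use this overlap to compare the structures that they carry. We work with $\mu^+$, and each statement has a counterpart for $\mu^-$.

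\subsection{Projection exponents}
Let $m_g$ be the ergodic component of $\hat\nu$ at $g$ for the map $a$. By Hopf's argument, on a set of full measure it is constant along the stable and unstable horospheres of the frame flow. Let $P_g$ be the law of $([\mu^+_{g'}+p],p)$ when $(g',p)$ has law $m_g\otimes\Leb_{[0,1)^d}$. Let $S_g^\pm$ be the span of the support of $\mu_g^\pm$.

\begin{lemma}\label{expo}
For almost every $g$, $P_g$ is an ergodic CP-distribution, generated almost everywhere by a translate of $\mu_g^+$. Its exponents $\beta_g$ have the following properties.
\begin{enumerate}[(a)]
\item We have $\dim\pi_V\mu_g^+\geq\beta_g(V)$ for every $V$, and $\beta_g(\{0\})=h$.
\item The subspace $S_g^+$ depends only on $m_g$. We have $\beta_g(V)=\beta_g(V\cap S_g^+)$, and $\beta_g(V)>0$ unless $V\supset S_g^+$.
\end{enumerate}
\end{lemma}
\begin{proof}
For $\mu_g^+$-almost every $u$, the frame $g'=g\circ(x\mapsto x+u)$ is typical, with $m_{g'}=m_g$ and $\mu^+_{g'}=\mu_g^+-u$. So \eqref{scal}, Birkhoff's theorem and Lemma~\ref{translate} give the assertion on generation, and $P_g$ is a CP-distribution. It is ergodic, being a factor of the product of $(m_g,a)$ with the doubling map of the torus. Property (a) follows from \eqref{dimbeta}, \eqref{fatou} and (F1).

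By submodularity, there is a smallest subspace $S$ with $\beta_g(S)=0$. By \eqref{incr}, $h_S(n)$ is bounded, so $\pi_S\mu$ is purely atomic $P_g$-almost surely. Thus the function $F(\mu,z)=\mu(z+S)$ is almost surely positive, and $F\circ T^i\to1$ by martingale convergence. By invariance, $F=1$. In view of \eqref{scal}, $\mu^+_{g'}$ is carried by $S$ for $m_g$-almost every $g'$. By (a), it is carried by no smaller subspace. This gives (b).
\end{proof}

By ergodicity of $\nu$, the dimension of $S_g^+$ is constant. In this section we call it $k$, and we shall prove that $k=\kappa-1$. As $h>0$, we have $k\geq1$. Put $\Sigma_g^\pm=g(S_g^\pm\cup\{\infty\})$ and
\[b_j=b_j(g)=\min\{\beta_g(V):\dim V=j\}\qquad(0\le j\le d).\]
Then $b_0=h$ and $b_{k-1}>0$.

\subsection{Overlapping plaques}
A \emph{plaque} is a pair $(g,p)\in G\times[0,1)^d$. It has a chart $\Phi(x)=g(x-p)$ and a measure $\mu=[\mu_g^++p]$, which lives on $p+S_g^+$. For almost every plaque, $\mu$ generates $P_g$ almost everywhere.

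Fix $c_0>0$ and consider the plaques with $b_{k-1}\geq c_0$. Let $\eps>0$ be small compared with $c_0$. We apply Lemma~\ref{frostman} to each Grassmannian and use (F2). For almost every plaque, this gives $\eta$, $C$, a set $E$ as in (F2), and a set $A\subset p+S_g^+$ in the unit cube, such that $\mu(A)\geq1/2$, $\Phi(A)\subset E$ and
\begin{equation}\label{plaque}\mu(A\cap Z)\le C2^{\eps n-b_j(n-i)}\mu(Q)\end{equation}
whenever $Z\subset Q\in\D_i$ satisfies \eqref{tube} with $\dim V=j$. In fact $\mu(A)$ can be taken as close to $1$ as we wish.

We divide these plaques into countably many \emph{families}. Within a family, $E$, $\eta$ and $C$ are fixed, each $b_j$ varies by at most $\eps$, and the charts lie in a small neighbourhood of one element of $G$. For two plaques of a family, $\Theta=\Phi'^{-1}\Phi$ is then $C^2$-close to the identity near the unit cube. Below, constants in $\lesssim$ may depend on the family. Constants in $O(\eps)$ and $O(\eps n)$ depend only on $d$, $h$ and $c_0$, for $n$ large.

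\begin{lemma}\label{sublevel}
Let $f$ be a polynomial of degree at most $2$ on $p+S_g^+$. Let $\|f\|>0$ be the norm of its coefficients in orthonormal coordinates centred at $p$. Then
\[\mu(A\cap\{|f|\le\delta\|f\|\})\lesssim\delta^{c_0/8}.\]
\end{lemma}
\begin{proof}
Assume that $\|f\|=1$, that $\delta$ is small, and that the set is not empty. Then the affine map $\nabla f$ has norm $\gtrsim1$. So the points of the cube where $|\nabla f|\le\delta^{1/4}$ lie within $O(\delta^{1/4})$ of a hyperplane of $p+S^+_g$. By \eqref{plaque}, they contribute $\lesssim\delta^{(c_0-\eps)/4}$.

In each cube of side about $\delta^{1/2}$, the remaining points lie within $O(\delta^{3/4})$ of such a hyperplane, by Taylor's formula. By \eqref{plaque}, they contribute $\lesssim\delta^{c_0/4-3\eps/4}$ in total.
\end{proof}

The same proof applies to the translate of $\mu_g^+$ in Lemma~\ref{expo}. It shows that $\mu_g^+$ gives no mass to the zero set of a non-zero polynomial of degree at most $2$ on $S_g^+$.

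\begin{lemma}\label{overlap}
Let $r>0$ be small. Among any $\lceil r^{-3\eps}\rceil$ plaques of a family, there are two for which the set
\[A^*=\{x\in A:\operatorname{dist}(\Theta x,A')\lesssim r\}\]
satisfies $\mu(A^*)\geq r^{5\eps}$.
\end{lemma}
\begin{proof}
Partition $E$ into $\mathfrak n=\lceil r^{-h-\eps}\rceil$ cells, possibly empty, of diameter at most $r$. By \eqref{plaque} with $j=0$, each cell has mass $\lesssim r^{h-\eps}$ for $\Phi(\mu|_A)$. Call a cell heavy for the plaque if this mass is at least $1/(4\mathfrak n)$. The heavy cells carry mass at least $1/4$, so they make up a proportion $\gtrsim r^{2\eps}$ of all cells. By the Cauchy--Schwarz inequality, two of the plaques have $\gtrsim r^{4\eps}\mathfrak n$ heavy cells in common. These cells have total mass $\gtrsim r^{4\eps}$.
\end{proof}

\subsection{Proof of Theorem~\ref{rigid}(i)}
We view $\partial\Hy^N$ as the set of null lines of the Minkowski space $\R^{d+2}$, the point $x\in\R^d$ being the line of $\mathbf v(x)=(x,1,|x|^2)$. The group $G$ acts linearly, and a $k$-sphere is identified with the $(k+2)$-dimensional subspace that it spans.

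\emph{Step 1: the spheres $\Sigma_g^+$ lie in a set of packing dimension zero.} Take two plaques as in Lemma~\ref{overlap}, with spheres $\Sigma$ and $\Sigma'$. Let $\ell$ be a unit linear form vanishing on $\Sigma'$. The polynomial $f(x)=\ell(\Phi\mathbf v(x))$ satisfies $|f|\lesssim r$ on $A^*$. By Lemma~\ref{sublevel}, its norm on $p+S_g^+$ is $\lesssim r^{1-40\eps/c_0}$. This norm is comparable to the norm of $\ell|_\Sigma$. So $\Sigma$ and $\Sigma'$ are at distance less than $r^{1/2}$ in the Grassmannian.

The spheres of one family thus form a set of upper box dimension at most $6\eps$. We let $\eps$, and then $c_0$, tend to zero along sequences. This proves the claim for almost every $g$.

\emph{Step 2: $S_g^-=S_g^+$.} For $\mu_g^-$-almost every $w$, the corresponding frame on the stable horosphere of $g$ has the same ergodic component as $g$, hence the same $S^+$. In the coordinate $w$, its sphere $\Sigma^+$ is therefore the affine plane $w+S_g^+$. By Step 1, $\pi_{S_g^+}\mu_g^-$ has dimension zero. Lemma~\ref{expo} for $\mu^-$ gives $S_g^-\subset S_g^+$, and the other inclusion is symmetric. From now on we drop the signs.

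\emph{Step 3: there are countably many spheres.} We produce an equivariant measure on tangent directions from pairs of nearby spheres. This resembles an argument of Ioana \cite{Io}.

Let $\tau$ be the law of $\Sigma$ under a probability measure equivalent to $\theta$. It is quasi-invariant and ergodic for $\Gamma$, so it is either purely atomic or non-atomic. Suppose that it is non-atomic. Embed the Grassmannian in a Euclidean space. By Step 1, $\tau$ has local dimension zero almost everywhere. Hence, for almost every $\Sigma$ and every $K>1$,
\begin{equation}\label{flat}\frac{\tau(B(\Sigma,2^{-i}/K))}{\tau(B(\Sigma,2^{-i}K))}\longrightarrow1\quad\text{in Ces\`aro mean.}\end{equation}

Let $\tau_{\Sigma,i}$ be $\tau$ conditioned on $B(\Sigma,2^{-i})$. Each $\gamma\in\Gamma$ is bi-Lipschitz. Almost surely, $\gamma\Sigma$ is a Lebesgue point of $d(\gamma\tau)/d\tau$ with a positive value. With \eqref{flat}, this shows that $\gamma\tau_{\Sigma,i}-\tau_{\gamma\Sigma,i}$ tends to zero in total variation, in Ces\`aro mean.

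Let $\rho_{\Sigma,i}$ be the law of the direction from $\Sigma$ to a point of law $\tau_{\Sigma,i}$. As $\tau$ has no atoms, this is a probability measure on the projective tangent space of the Grassmannian at $\Sigma$. Take a subsequence along which $\frac1n\sum_{i<n}\rho_{\Sigma,i}(\varphi)$ converges weakly in $L^2(\tau)$ for every continuous $\varphi$. Since these functions are bounded, the convergence also holds against $L^1(\tau)$, and it is preserved by composition with $\gamma$. The limit is thus a measurable family of probability measures with $\gamma\rho_\Sigma=\rho_{\gamma\Sigma}$.

The measure $g^{-1}\rho_{\Sigma_g}$ depends only on $\Gamma g$, and its $\hat\nu$-average is an $a_t$-invariant probability measure. The subspace $\Sigma_0=g^{-1}\Sigma_g$ contains the two null lines $0$ and $\infty$. The map $a_t$ has eigenvalues $e^{\pm t}$ on these lines and acts trivially on their orthogonal complement. So it fixes $\Sigma_0$ and acts diagonally, with positive eigenvalues, on the tangent space $\operatorname{Hom}(\Sigma_0,\R^{d+2}/\Sigma_0)$. By Poincar\'e recurrence, $g^{-1}\rho_{\Sigma_g}$ is almost surely carried by eigendirections. An eigenvector is a linear map which vanishes on at least one of the two null lines.

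Choose measurably a non-zero map $B_\Sigma$ whose direction is in the support of $\rho_\Sigma$. We have shown that almost every geodesic has an endpoint in $\ker B_\Sigma$, a proper subspace of its sphere $\Sigma$. But $\Sigma$ is determined by the backward endpoint. By the remark after Lemma~\ref{sublevel}, the forward endpoint is then almost surely outside $\ker B_\Sigma$. By Step 2 and symmetry, so is the backward endpoint. This is a contradiction, so $\tau$ is purely atomic.

It follows that $\kappa\le k+1$. By Lemma~\ref{expo}, $\mu_g^+$ charges no affine subspace of dimension less than $k$, so $\kappa=k+1$.\qed

\subsection{Proof of Theorem~\ref{rigid}(ii)}
By Lemma~\ref{expo}(a), it suffices to prove that $b_j+hj/k\geq h$ for all $j$, almost surely. Suppose that this fails on a set of positive measure. As in the construction of a Harder--Narasimhan filtration, let $j$ be the largest minimizer of $b_j+hj/k$. Then $0<j<k$. Restricting to a smaller set of positive measure, we may assume that $j$ is constant, that $b_{k-1}\geq c_0$, and that for some $c_1>0$
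\begin{equation}\label{gap}b_{j-q}+b_{j+q}\geq2b_j+c_1\qquad(1\le q\le\min\{j,d-j\}).\end{equation}
Choose, measurably in $m_g$, a subspace $W$ of dimension $j$ with $\beta_g(W)=b_j$. By Lemma~\ref{expo}(b) and minimality, $W\subset S_g$. We fix $s>0$ small in terms of $c_1$ and $d$, and then $\eps$ small in terms of all the preceding constants.

\emph{Step 1: $\pi_WA$ is small.} Under $P_g$, consider the non-negative variables
\[-\frac1n\log_2\pi_W\mu\big((\pi_Wz)_n\big).\]
Their lower limit is almost surely at least $b_j$, by \eqref{dimbeta}, and their mean tends to $b_j$. So they tend to $b_j$ in $L^1$, also after integration in $g$. They therefore converge almost surely along a subsequence of $n$, to which we restrict. Shrinking the sets $A$ and subdividing the families, we get a family of positive outer measure such that, for large $n$ and all its plaques,
\begin{equation}\label{cover}\pi_WA\text{ meets at most }2^{(b_j+\eps)n}\text{ cubes of }\D_n.\end{equation}

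\emph{Step 2: two transverse foliations.} Put $r=2^{-n}$. By (F1) for $\mu^-$, the backward endpoints $\Phi(\infty)$ of the family form a set of lower box dimension at least $h$. So we can find $\lceil r^{-3\eps}\rceil$ plaques whose backward endpoints are $r^{4\eps/h}$-separated. Take two of them as in Lemma~\ref{overlap}, with subspaces $W$ and $W'$.

The point $\zeta=\Theta^{-1}(\infty)$ is finite, and $|\zeta|\lesssim r^{-4\eps/h}$. Let $R_v$ be the reflection in $v^\perp$. Up to a scalar, $D\Theta(x)$ is $R_{x-\zeta}$ followed by a fixed orthogonal map. So the derivative of $\pi_{W'}\circ\Theta$ at $x$ has kernel $W(x)=R_{x-\zeta}W''$, for a fixed subspace $W''$ of dimension $j$. The matrix
\[F(x)=|x-\zeta|^2\big(R_{x-\zeta}\pi_{W''}-\pi_WR_{x-\zeta}\big)\]
is a polynomial of degree at most $2$ in $x$, and $\|F(x)\|=|x-\zeta|^2\|\pi_{W(x)}-\pi_W\|$.

At a unit vector $v$, the quadratic part of $F$ has norm $\|\pi_{W''}-\pi_{R_vW}\|$. Since $\{0\}\neq W\subsetneq S_g$, there are unit vectors $v_1\in W$ and $v'\in S_g\cap W^\perp$. Put $v_2=(v_1+v')/\sqrt2$. Then $R_{v_1}W=W$, while $R_{v_2}W$ contains $v'$. These two subspaces are at distance $1$, so one of them is at distance at least $1/2$ from $W''$.

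Hence some entry of $F$ has norm $\gtrsim1$ on $p+S_g$. By Lemma~\ref{sublevel},
\begin{equation}\label{angle}\|\pi_{W(x)}-\pi_W\|\geq r^{O(\eps)}\end{equation}
on at least half of $A^*$ in measure.

\emph{Step 3: choice of a scale.} Put $l_q=\lfloor s^qn/2\rfloor$. There are $j<d$ principal angles between $W$ and $W(x)$. So one of the intervals $(2^{-l_q},2^{-l_{q+1}}]$, $0\le q<d$, contains none of their sines. We thus find $l=l_q$ and a set $A^{**}\subset A^*$ of measure at least $r^{6\eps}$, on which \eqref{angle} holds and each sine is either at most $2^{-l}$ or at least $2^{-sl-1}$. By \eqref{angle} and the choice of $\eps$, the largest sine is of the second kind.

Put $i=n-l\geq n/2$. Let $X$ be a random point with law $\mu$ conditioned on $A^{**}$.

\emph{Step 4: comparison of entropies.} Let $f$ be $\pi_W$ or $\pi_{W'}\circ\Theta$. By \eqref{cover} for the two plaques and the definition of $A^*$,
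\[H((fX)_n)\le b_jn+O(\eps n).\]
On cubes of a small fixed size, the preimages under $f$ of balls of radius $2^{-i}$ are bounded unions of sets satisfying \eqref{tube} at level $i$, with $\dim V=j$. The law of $X$ is at most $r^{-6\eps}\mu|_A$, so \eqref{plaque} gives $H((fX)_i)\geq b_ji-O(\eps n)$. Therefore
\begin{equation}\label{up}H((fX)_n\mid X_i)\le b_jl+O(\eps n).\end{equation}

On the other hand, let $V$ be a subspace depending on the cube $X_i$. Jensen's inequality gives $\sum_Q\Pr(X\in Q)\log\big(\mu(Q)/\Pr(X\in Q)\big)\le0$, the sum being over $Q\in\D_i$. Hence \eqref{plaque} yields
\begin{equation}\label{down}H((\pi_VX)_n\mid X_i)\geq l\,\E\,b_{\dim V}-O(\eps n).\end{equation}

In each cube $Q\in\D_i$ meeting $A^{**}$, choose a point $x_Q\in A^{**}$. As $2i\geq n$, the map $\pi_{W'}\circ\Theta$ agrees on $Q$, up to $O(2^{-n})$, with an affine map whose kernel is $W(x_Q)$ and which has bounded distortion on $W(x_Q)^\perp$. Move $W(x_Q)$ by $O(2^{-l})$ so that its small principal angles with $W$ become zero, and call the result $W_Q$. This changes the projection on $Q$ by a translation and an error $O(2^{-n})$. So \eqref{up} also holds for the map equal to $\pi_{W_Q}$ on each $Q$.

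Now $W_Q\neq W$, and all non-zero sines between them are at least $2^{-sl-1}$. We apply \eqref{submod} in each cube and average over the cubes. By \eqref{up}, \eqref{down} and \eqref{gap},
\[2b_jl+O(\eps n)\geq(2b_j+c_1)l-O(sl),\]
where the constant in $O(sl)$ depends only on $d$. Since $l\geq s^dn/2$, this contradicts the choice of $s$ and $\eps$. The theorem is proved.\qed

\end{document}
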